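\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Homeo}{\mathrm{Homeo}^+}
\newcommand{\bsig}{\bar\sigma}

\title[A finitely presented group with strong fixed-point properties]{A finitely presented torsion-free simple group with strong fixed-point properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented torsion-free simple group that fixes a point whenever it acts on a finite-dimensional CW-complex with finite Betti numbers over some field. Moreover, the fixed-point set has the same homology as the complex.
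\end{abstract}

\maketitle

\section{Introduction}

In \cite{Pet}, Petrosyan found uncountably many finitely generated torsion-free simple groups that fix a point whenever they act on a finite-dimensional CW-complex with finite rational Betti numbers. They are Tarski monsters obtained by the small cancellation method of Fournier-Facio and Sun \cite{FFS}, which does not yield finitely presented groups. In this paper, we give a finitely presented example and determine the homology of its fixed-point sets.

Say that a group $G$ has the {\it strong Smith property} if the following holds for every finite-dimensional $G$-CW-complex $X$ and every abelian group $R$: if $G$ acts trivially on $H_*(X;R)$, then the inclusion induces an isomorphism $H_*(X^G;R)\cong H_*(X;R)$.

\begin{thm}\label{main}
There is a finitely presented torsion-free infinite simple group $G$ with the strong Smith property. In particular, if $G$ acts on a finite-dimensional CW-complex $X$ with finite Betti numbers over some field $\Bbbk$, then $H_*(X^G;\Bbbk)\cong H_*(X;\Bbbk)$, and the action has a global fixed point.
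\end{thm}

Compared with \cite[Thm.~1.1]{Pet}, finite generation is improved to finite presentation, the field is arbitrary, and the fixed-point set carries all the homology of $X$.

The model for such results is Smith's theorem on finite $p$-groups \cite{Smith}. Infinite finitely generated groups that fix a point in every finite-dimensional mod-$p$ acyclic complex were first built in \cite{ABJ}. That paper and \cite{CK} also contain finitely presented groups with no non-trivial action on a contractible manifold. All of these examples depend on torsion. The first torsion-free groups that fix a point in every finite-dimensional contractible complex are those of \cite{FFS}, and they are not finitely presented. For lattices in higher rank simple groups, finite orbits in acyclic complexes of dimension below the rank were recently obtained in \cite{BBBS}, from the vanishing of cohomology with $L^1$-coefficients. We know of no earlier finitely presented torsion-free group, simple or not, that fixes a point in every finite-dimensional contractible complex, apart from the trivial group.

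The hypothesis in the strong Smith property is the weakest possible, since the conclusion forces $G$ to act trivially on homology. Finite-dimensionality is needed, as the action on $EG$ shows. So is the cell structure: our group acts on $\R$ by homeomorphisms without a fixed point.

There are only countably many finitely presented groups. If finite generation is enough, then the construction gives an uncountable family, as in \cite{Pet}.

\begin{thm}\label{embed}
Every countable left-orderable group embeds in a finitely generated torsion-free simple group with the strong Smith property. Hence there are $2^{\aleph_0}$ pairwise non-isomorphic such groups.
\end{thm}

One feature of the groups in \cite{Pet} is lost. Ours contain a Higman--Thompson group, so they are not Tarski monsters. We also do not know whether the group in Theorem \ref{main} is of type $F_\infty$.

The main idea is to let a group act on a circle so that the subgroups supported on arcs admit infinite repetition. For these subgroups we prove a vanishing theorem for homology with coefficients in functions on an arbitrary set. It combines Mather's infinite repetition trick \cite{Mather} and the inductive scheme of \cite{BDH,Berrick} with a swindle in the coefficients. A Helly-type argument, in the tradition of \cite{ABJ,Farb}, then passes from arcs to the circle. Finite presentability comes from a repetition operator that is defined in terms of its own square. To be both simple and torsion-free, we follow Hyde and Lodha \cite{HL23}, in the form suggested by Belk and recorded there: the group commutes with a homeomorphism of $\R$ none of whose non-trivial powers it contains. We build this homeomorphism from an exotic automorphism of the kind found by Brin and Guzm\'an \cite{BG}.

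\section{Background}

\subsection{Homology and finite presentations}
As in \cite{Pet}, complexes are non-empty and actions are admissible: an element that stabilises a cell fixes it pointwise. We write $K'$ for the commutator subgroup of $K$, and $[g,h]=ghg^{-1}h^{-1}$.

Group homology commutes with directed unions of groups and modules, and inner automorphisms act trivially on it \cite{Brown}. The Lyndon--Hochschild--Serre spectral sequence gives the following, for a $(Y\times Z)$-module $N$:
\begin{equation}\label{lhs}
\text{if $H_q(Y;N)=0$ for all $q<k$, then $H_k(Y;N)\to H_k(Y\times Z;N)$ is onto.}
\end{equation}

We will use Brown's criterion \cite{Brown84,Brown87}: a group is finitely presented if it acts on a contractible simplicial complex with finitely presented simplex stabilisers and finitely many orbits of simplices in each dimension.

\subsection{Triadic maps}
A {\it triadic point} is a number $j3^{-n}$ with $j,n\in\Z$ and $n\geq0$. It is {\it even} or {\it odd} according to the parity of $j$. A {\it triadic interval} is a compact interval with distinct triadic endpoints. A {\it triadic map} is an increasing piecewise linear homeomorphism between triadic intervals, with finitely many breakpoints, all triadic, and with slopes in $3^{\Z}$. Such a map either preserves the parity of every triadic point, and is called {\it even}, or reverses it, and is called {\it odd}.

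Two triadic intervals whose corresponding endpoints have the same parity are related by an even triadic map, since they can be cut into equally many intervals with lengths in $3^\Z$. Hence even triadic maps on finitely many disjoint intervals extend across the gaps between them, provided that their images are disjoint and in the same order. We call this {\it interpolation}. The triadic self-maps of $[0,1]$ form the Higman--Thompson group $F=F_3$, which is finitely presented \cite{Brown87}.

A {\it chart} is an even triadic map $e$ from $[0,1]$ onto an interval of $\R$. For any increasing embedding $e:[0,1]\to\R$ and any $g\in\Homeo[0,1]$, let $\sigma_e(g)$ be $ege^{-1}$ extended by the identity.

For a word $u$ in $\{0,1,2\}$, let $I_u$ be the interval of numbers with a ternary expansion starting with $u$. Let $e_u:[0,1]\to I_u$ be the increasing affine bijection, and put $\sigma_u=\sigma_{e_u}$. The {\it parity} of $u$ is that of its number of $1$'s, and equals the parity of $e_u$. A {\it partition} is a finite set of words whose intervals tile $[0,1]$.

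\section{Proof of Main Results}

\subsection{A vanishing theorem}
Call a class $\cD$ of groups {\it repeating} if every $K\in\cD$ is perfect and every finitely generated $A\leq K$ satisfies the following.
\begin{enumerate}[(D1)]
\item There is $t\in K$ such that $A$ commutes with $t^jAt^{-j}$ for all $j\geq1$.
\item There are pairwise commuting subgroups $K_1,K_2,K_3\leq K$ in $\cD$ and homomorphisms $\alpha_i:A\to K_i$ such that $\alpha_1$ is conjugate in $K$ to the inclusion, and the pointwise product $\alpha_1\alpha_2\alpha_3$ is conjugate in $K$ to $\alpha_3$.
\end{enumerate}
The finite direct products of members of a repeating class again form a repeating class.

Given a finitely generated $A\leq K\in\cD$, choose a finitely generated $A_1\leq K$ with $A\leq A_1'$. Choose $t$ as in (D1) for $A_1$, and put $A^\dagger=\langle A_1,t\rangle$. Then
\begin{equation}\label{dagger}
\text{$A$ dies in every quotient of $A^\dagger$ that is finite or onto which $A$ surjects,}
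\end{equation}
because in both cases the image of $A_1$ is abelian.

Fix an abelian group $E$. For a $K$-set $\Omega$ and $A\leq K$, let $\Omega_A=\Omega\smallsetminus\Omega^A$ be the set of points moved by $A$. For $\Sigma\subseteq\Omega$, let $E^\Sigma$ be the group of all functions $\Omega\to E$ that vanish outside $\Sigma$. Define the $K$-module
$$M_K(\Omega)=\bigcup\,\{E^{\Omega_A}\mid A\leq K\text{ finitely generated}\}.$$

\begin{thm}\label{vanish}
If $K$ belongs to a repeating class $\cD$, then $H_k(K;M_K(\Omega))=0$ for every $K$-set $\Omega$ and all $k\geq0$.
\end{thm}

\begin{lem}\label{rays}
Let $A\times B$ act on a set $\Sigma$. Suppose that $B$ is finitely generated and that all its orbits on $A\backslash\Sigma$ are infinite. Then $H_*(A;E^\Sigma)\to H_*(A\times B;E^\Sigma)$ is zero.
\end{lem}

\begin{proof}
Let $S$ be a finite symmetric generating set of $B$. Each component of the Schreier graph on $A\backslash\Sigma$ is infinite and locally finite. If a ball is removed from it, all but finitely many vertices lie in infinite components of the remainder. So we can choose a simple ray from each vertex $O$ in such a way that every vertex lies on only finitely many rays. Write this ray as $(b_{O,j}O)_{j\geq0}$, where $b_{O,0}=1$ and $b_{O,j+1}=s_{O,j}b_{O,j}$ with $s_{O,j}\in S$. For $s\in S$ and $\varphi\in E^\Sigma$, put
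$$\Psi_s\varphi=\sum_{(O,j):\ s_{O,j}=s}b_{O,j}\cdot(\varphi|_O).$$
The sum is finite at each point, and $\Psi_s$ is $A$-equivariant. Telescoping gives $\sum_s(1-s)\Psi_s=\mathrm{id}$. Each $1-s$ becomes zero in the homology of $A\times B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Let $k\geq0$, and assume the theorem in degrees less than $k$ for all members of $\cD$. Write $M=M_K(\Omega)$. Throughout, $A$ and $B$ are finitely generated. Suppose that $\alpha:A\to K$ is a homomorphism, that $\Sigma\subseteq\Omega_{\alpha(A)}$ is $\alpha(A)$-invariant, and that $x\in H_k(A;E^\Sigma)$. We write $[\alpha,x]$ for the image of $x$ in $H_k(K;M)$.

\smallskip
\noindent{\it Claim 1. Let $Y,Z\leq K$ be commuting members of $\cD$, and let $A\leq Y$ and $B\leq Z$. Then $H_k(A;E^{\Omega_A\cap\Omega_B})\to H_k(K;M)$ is zero.}

Let $N\leq M$ be the union of the groups $E^{\Omega_A\cap\Omega_B}$ over all such $A$ and $B$. It is the directed union of the $Z$-modules $M_Z(\Omega_A)$, so $H_q(Z;N)=0$ for $q<k$. By \eqref{lhs}, $H_k(Z;N)$ surjects onto $H_k(Y\times Z;N)$. So, after enlarging $A$ and $B$, we may assume that a given class $x\in H_k(A;E^\Sigma)$, where $\Sigma=\Omega_A\cap\Omega_B$, has the same image in $H_k(A\times B;E^\Sigma)$ as some $y\in H_k(B;E^\Sigma)$.

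Let $\Sigma_1$ be the set of $\omega\in\Sigma$ such that $A\omega$ has an infinite $B^{\dagger\dagger}$-orbit in $A\backslash\Omega$, and let $\Sigma_2=\Sigma\smallsetminus\Sigma_1$. Both sets are $(A\times B)$-invariant.

If $\omega\in\Sigma_2$, then $B\omega$ has an infinite $A^{\dagger\dagger}$-orbit in $B\backslash\Omega$. Indeed, otherwise \eqref{dagger} gives
$$A\omega\subseteq A^\dagger\omega\subseteq B\omega\subseteq B^\dagger\omega\subseteq A\omega,$$
so all these sets equal a single set $O$. The action of $A^\dagger$ on $O$ commutes with the transitive action of $B$, so an element of $A^\dagger$ that fixes $\omega$ acts trivially on $O$. Thus $A$ and $A^\dagger$ have the same image in $\mathrm{Sym}(O)$. By \eqref{dagger}, $A$ fixes $\omega$, a contradiction.

Write $x=x_1+x_2$ and $y=y_1+y_2$ according to $\Sigma=\Sigma_1\sqcup\Sigma_2$. By Lemma \ref{rays}, applied to $B^{\dagger\dagger}\Sigma_1\subseteq\Omega_A$ and to $A^{\dagger\dagger}\Sigma_2\subseteq\Omega_B$, the classes $x_1$ and $y_2$ vanish in $H_k(K;M)$. Since $x_2$ and $y_2$ have the same image there, the claim follows.

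\smallskip
\noindent{\it Claim 2. Let $Y\leq K$ be in $\cD$. Let $\alpha:A\to Y$ and $\beta:A\to K$ be homomorphisms, and suppose that $B=\beta(A)$ centralises $Y$ and fixes $\Sigma$ pointwise. Then $[\alpha\beta,x]=[\alpha,x]$.}

The group $B$ acts trivially on $N=M_Y(\Omega^B)\leq M$. By induction and \eqref{lhs}, the map $H_k(Y;N)\to H_k(Y\times B;N)$ is onto. The projection to $Y$ induces a left inverse, which is therefore injective. The classes $(\alpha,\beta)_*x$ and $(\alpha,1)_*x$ have the same projection, so they are equal. This proves the claim.

\smallskip
Every class in $H_k(K;M)$ comes from $H_k(A;E^{\Omega_A})$ for some $A\leq K$. Take $\alpha_1,\alpha_2,\alpha_3$ as in (D2), put $\gamma=\alpha_1\alpha_2\alpha_3$, and let $t\gamma t^{-1}=\alpha_3$. Put $\Sigma_i=\Omega_{\alpha_i(A)}$ and
$$\Pi=\Sigma_1\smallsetminus(\Sigma_2\cup\Sigma_3),\qquad \Pi'=\Sigma_3\smallsetminus(\Sigma_1\cup\Sigma_2).$$
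After conjugating and applying Claim 1, the given class is $[\alpha_1,x]$ with $x\in H_k(A;E^\Pi)$.

Let $A$ act on $\Pi\sqcup\Pi'$ through $\gamma$. This action agrees with $\alpha_1$ on $\Pi$ and with $\alpha_3$ on $\Pi'$. So the operator
$$\Psi:E^{\Pi\sqcup\Pi'}\to E^{\Pi'},\qquad \Psi\varphi=(t\varphi)|_{\Pi'},$$
is $A$-equivariant. The sets $\Pi_0=\Pi$ and $\Pi_{j+1}=t\Pi_j\cap\Pi'$ are pairwise disjoint, because $t$ is injective and $\Pi\cap\Pi'=\emptyset$. Hence $\sum_{j\geq1}\Psi^j$ is a well-defined $A$-map $E^\Pi\to E^{\Pi'}$. Let $y$ be the image of $x$ under this map. Then $\Psi_*(x+y)=y$, and
$$[\alpha_1,x]+[\alpha_3,y]=[\gamma,x+y]=[\alpha_3,t_*(x+y)]=[\alpha_3,\Psi_*(x+y)]=[\alpha_3,y].$$
The first equality is Claim 2 and the second is conjugation by $t$. The third is Claim 1, since $t(\Pi\sqcup\Pi')\subseteq\Sigma_3$ and $\Sigma_3\smallsetminus\Pi'\subseteq\Sigma_1\cup\Sigma_2$. Therefore $[\alpha_1,x]=0$.
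\end{proof}

For a $K$-CW-complex $X$, let $\cM_K^*$ be the union of the cellular cochain complexes $C^*(X,X^A;E)$ over all finitely generated $A\leq K$.

\begin{cor}\label{local}
Let $K$ belong to a repeating class, and let $X$ be a finite-dimensional $K$-CW-complex. If $K$ acts trivially on $H^*(X;E)$, then $H^*(\cM_K^*)=0$.
\end{cor}

\begin{proof}
We have $\cM^j_K=M_K(\Omega)$, where $\Omega$ is the set of $j$-cells. Suppose that $m$ is maximal with $H^m(\cM_K^*)\neq0$, and let $Z^m$ be the module of $m$-cocycles. Theorem \ref{vanish} and the finite exact sequence $0\to Z^m\to\cM_K^m\to\cM_K^{m+1}\to\cdots\to0$ give $H_*(K;Z^m)=0$. So $H^m(\cM_K^*)$ has no non-zero quotient with trivial action.

For $g\in K$ and a cochain $\varphi$, the cochain $g\varphi-\varphi$ vanishes on $X^{\langle g\rangle}$. So $K$ acts trivially on $C^*(X;E)/\cM_K^*$. Thus both outer terms of the exact sequence
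$$H^{m-1}\big(C^*(X;E)/\cM_K^*\big)\to H^m(\cM_K^*)\to H^m(X;E)$$
are trivial modules. It follows that the second map is zero, and then that the middle term is zero. This is a contradiction.
\end{proof}

\subsection{A finitely presented group with infinite repetition}
Consider the even words
$$a=101,\qquad b=11,\qquad c=121.$$
Their non-empty proper prefixes are odd, and $I_a,I_b,I_c$ are disjoint subintervals of $I_1$. Let $\cL$ be the set of words in $a,b,c$ that contain exactly one more $a$ than $b$, and that have no proper prefix of this kind. No word of $\cL$ is a prefix of another, and $\cL=\{a\}\sqcup b\cL\cL\sqcup c\cL$. Define an injective endomorphism of $\Homeo[0,1]$ by
$$\theta(g)=\prod_{u\in\cL}\sigma_u(g).$$
Then $\theta^k(g)=\prod_{u\in\cL^k}\sigma_u(g)$, and so
\begin{equation}\label{rec}
\theta g=\sigma_a(g)\;\sigma_b(\theta^2g)\;\sigma_c(\theta g).
\end{equation}
The homeomorphism $\theta g$ is supported in $I_1$. If $g\neq1$, its support has infinitely many components, so it is not triadic. Put
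$$H=\langle\,\theta^k(F)\mid k\geq0\,\rangle.$$
For each even word $u$, choose by interpolation $t_u\in F$ that agrees with $e_u$ on $I_1$. Then $\sigma_u(g)=t_ugt_u^{-1}$ for every $g$ supported in $I_1$. In particular, $\sigma_u(H)\leq H$.

\begin{prop}\label{Hfp}
The group $H$ is finitely presented. Every $h\in H$ can be written as
\begin{equation}\label{nf}
h=f\prod_u\sigma_u(\theta h_u),\qquad f\in F,\quad h_u\in H,
\end{equation}
where $u$ runs over the even words of a partition, which may be taken arbitrarily fine.
\end{prop}

\begin{proof}
{\it Step 1: a finitely presented cover.} Let $S$ be a finite generating set of $F$. By \eqref{rec}, $\theta^2(F)\leq\langle F,\theta(F)\rangle$, so $S\cup\theta S$ generates $H$. Let $\Phi$ be the free group on $S\sqcup\theta S$, with its surjection $p:\Phi\to H$. Lift $\theta$ to an endomorphism of $\Phi$ that sends $s$ to $\theta s$. Choose a finite set $\cR\subset\ker p$ that contains defining relators of $F$ and such that, modulo $\cR$,
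\begin{itemize}
\item $\theta(\Phi)$ commutes with $\sigma_0(F)\times\sigma_2(F)$, the pointwise stabiliser of $I_1$ in $F$;
\item $t_0\theta(\Phi)t_0^{-1}$ commutes with $t_2\theta(\Phi)t_2^{-1}$.
\end{itemize}
This is possible because all these groups are finitely generated. In the quotient, define $\sigma_u(\theta w)=t_u\theta(w)t_u^{-1}$ for even $u$. For even $u,v$ and all $w,w'\in\Phi$, we then have:
\begin{enumerate}[(i)]
\item $f\sigma_u(\theta w)f^{-1}=\sigma_v(\theta w)$ whenever $f\in F$ satisfies $fe_u=e_v$ on $I_1$;
\item $\sigma_u(\theta w)$ commutes with $\sigma_v(\theta w')$ whenever $I_u$ and $I_v$ have disjoint interiors.
\end{enumerate}
Indeed, (i) holds because $t_v^{-1}ft_u$ fixes $I_1$ pointwise. For (ii), if $I_u$ is to the left of $I_v$, interpolation gives $f\in F$ with $fe_0=e_u$ and $fe_2=e_v$ on $I_1$.

Now add to $\cR$ the relations \eqref{rec} for $g\in S\cup\theta S\cup\theta^2S$. By (i) and (ii), the right-hand side of \eqref{rec} is multiplicative in $g$, both on words in $S$ and on $\theta(\Phi)$. So \eqref{rec} holds modulo $\cR$ for all such $g$.

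Let $N$ be the normal closure of $\cR\cup\theta\cR\cup\theta^2\cR$. For $r\in\cR$, relation \eqref{rec} with $g=\theta r$ shows that $\theta^3r\in N$. Hence $\theta(N)\leq N$. So $\widehat H=\Phi/N$ is a finitely presented group that contains $F$, carries an endomorphism $\theta$, and has a $\theta$-equivariant surjection $p:\widehat H\to H$.

Call $\theta^kf\in\widehat H$ a {\it letter} if $k\geq0$ and $1\neq f\in F$. Conjugating \eqref{rec} by $t_v$ gives, in $\widehat H$,
\begin{equation}\label{split}
\sigma_v(\theta^jf)=\sigma_{va}(\theta^{j-1}f)\,\sigma_{vb}(\theta^{j+1}f)\,\sigma_{vc}(\theta^jf)\qquad(v\text{ even},\ j\geq1).
\end{equation}

\smallskip
{\it Step 2: partitions adapted to a product of letters.} Say that a word $u$ is {\it good} for the letter $\ell=\theta^kf$ in either of two cases.
\begin{itemize}
\item The map $p(\ell)$ sends $I_u$ affinely onto $I_v$, for some $v$ of the same parity as $u$. We put $\ell u=v$.
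\item The word $u$ is even, and $p(\ell)$ agrees on $I_u$ with $\sigma_u(\theta^jf)$ for some $j\geq1$. We call $u$ {\it active} and put $\ell u=u$.
\end{itemize}
Call a prefix of $\xi\in\{0,1,2\}^{\mathbb N}$ {\it eligible} if it is even, or if $\xi$ has only finitely many even prefixes. We claim that all sufficiently long eligible prefixes $u$ of $\xi$ are good for $\ell$, and that the words $\ell u$ are eligible prefixes of a single sequence, with lengths tending to infinity.

This is clear if $k=0$. It is also clear if $\xi$ has a prefix $v\in\cL^k$, since $p(\ell)$ acts on $I_v$ as $\sigma_v(f)$. If some prefix $v$ of $\xi$ is incomparable with every word of $\cL^k$, then $p(\ell)$ is the identity on $I_v$. In the remaining case, $\xi$ is an infinite product of $a,b,c$ with no prefix in $\cL^k$. Its even prefixes are then words in $a,b,c$, and they are active by \eqref{split}. This proves the claim.

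Let $g=\ell_m\cdots\ell_1$ be a product of letters. By the claim, every $\xi$ has arbitrarily long prefixes $u$ such that $\ell_{i-1}\cdots\ell_1u$ is good for $\ell_i$ for all $i$. By compactness of $\{0,1,2\}^{\mathbb N}$, there is an arbitrarily fine partition $\cP_0$ consisting of such words. The sets $\cP_i=\ell_i\cP_{i-1}$ are again partitions.

\smallskip
{\it Step 3: the normal form in $\widehat H$.} Let $\cP$ be a partition into words that are good for $\ell=\theta^kf$. We show that, in $\widehat H$,
\begin{equation}\label{letter}
\ell=\bar f\prod_{u\in\cP\text{ active}}\sigma_u(\theta^{j_u}f),\qquad j_u\geq1,
\end{equation}
where $\bar f\in F$ satisfies $\bar fe_u=e_{\ell u}$ for all $u\in\cP$. If $k=0$, no word is active and there is nothing to prove.

If $k\geq1$, start from $\ell=\sigma_\emptyset(\theta^kf)$. Apply \eqref{split} to any factor $\sigma_v(\theta^jf)$ such that $j\geq1$ and $v$ has no prefix in $\cP$. This process terminates, since the words get longer. By (i), the factors with $j=0$ can be collected into an element $\bar f\in F$.

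For each remaining factor $\sigma_v(\theta^jf)$, the word $v$ has a prefix $u\in\cP$. Suppose that $u\neq v$. Then $u$ lies strictly between $v$ and the word that was split to produce $v$, so $u$ is odd. Hence $p(\ell)$ is affine on $I_u$, which is impossible as $\theta^jf$ is not triadic. So $v\in\cP$, and $\bar f$ is the identity on $I_v$. On every other interval of $\cP$, the map $p(\ell)$ agrees with the triadic map $\bar f$, so the corresponding word is not active. This proves \eqref{letter}.

Apply \eqref{letter} to each pair $(\ell_i,\cP_{i-1})$, and move the factors from $F$ to the left using (i). By (ii), we obtain
$$g=f\prod_{u\in\cP_0\text{ even}}\sigma_u(\theta g_u),\qquad f\in F.$$
Here $g_u$ is a product of letters, one for each $i$ such that $\ell_{i-1}\cdots\ell_1u$ is active for $\ell_i$. This proves \eqref{nf}. Note also that if some $\ell_i$ lies in $F$, then each $g_u$ is a product of fewer than $m$ letters.

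\smallskip
{\it Step 4: $p$ is injective.} Suppose that $p(g)=1$. We show that $g=1$ by induction on $m$. If no $\ell_i$ lies in $F$, then $g=\theta(g')$, where $g'$ is the product of $m$ letters with smaller exponents, and $p(g')=1$. So we may assume that some $\ell_i$ lies in $F$. In the normal form, $f^{-1}$ agrees with $\sigma_u(\theta p(g_u))$ on $I_u$. Since $f$ is triadic, $p(g_u)=1$ for all $u$, and then $f=1$. By induction each $g_u=1$, so $g=1$.
\end{proof}

\subsection{Groups acting on a twisted circle}
The {\it gaps} of the middle-thirds Cantor set are the intervals $I_{w1}$ with $w$ a word in $\{0,2\}$. Put $\rho(g)=\prod_w\sigma_{w1}(g)$. Let $f_0\in F$ map $I_{00},I_{01},I_{02},I_1,I_2$ affinely onto $I_0,I_1,I_{20},I_{21},I_{22}$, and put $\phi=\sigma_{00}(f_0)$. Then $\phi$ permutes the gaps affinely, so it commutes with every $\rho(g)$. This permutation has infinite order and fixes $I_1$, $I_{01}$ and $I_{21}$.

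The map $g\mapsto\rho(g)\phi$ is a contraction of $\Homeo[0,1]$ for the complete metric $\|g-h\|_\infty+\|g^{-1}-h^{-1}\|_\infty$. Let $\tau$ be its fixed point. Then
\begin{equation}\label{tau}
\tau^k=\phi^k\rho(\tau^k)\qquad(k\in\Z).
\end{equation}

\begin{lem}\label{twist}
\begin{enumerate}[(i)]
\item For every word $u$ and $k\in\Z$, the map $\tau^ke_u\tau^{-k}$ is triadic, of the same parity as $u$.
\item $\tau$ commutes with $e_a$, $e_b$ and $e_c$. Hence $\tau\theta(g)\tau^{-1}=\theta(\tau g\tau^{-1})$.
\item If $k\neq0$, then $\tau^k$ is affine on no interval.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{tau}, $\tau^ke_{w1}=e_{w'1}\tau^k$ whenever $\phi^k(I_{w1})=I_{w'1}$. So $\tau$ commutes with $e_1$, $e_{01}$ and $e_{21}$, which gives (ii). For $i=0,2$, we have $\rho(g)e_i=e_i\rho(g)$, and so $\tau^ke_i\tau^{-k}=\phi^ke_i\phi^{-k}$. This gives (i).

Every interval contains some $I_u$ with $u$ ending in $1$, and for such $u$ we have $\tau^ke_u=e_{u'}\tau^k$ for some word $u'$. So if $\tau^k$ is affine on an interval, it is affine on $[0,1]$, hence trivial. Then $\phi^k$ fixes every gap, and $k=0$.
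\end{proof}

Define $z\in\Homeo(\R)$ by $z(n+x)=n+2+\tau(x)$ for $n\in\Z$ and $x\in[0,1]$. Every triadic map is piecewise of the form $(n'+e_v)\circ(n+e_u)^{-1}$. So Lemma \ref{twist}(i) shows that $\tau$ normalises $F$, and that $z^ke\tau^{-k}$ is a chart whenever $e$ is. In particular, $z$ permutes the even points.

Call $P\leq\Homeo[0,1]$ {\it stable} if
$$F\leq P,\qquad \theta(P)\leq P,\qquad \sigma_b(P)\leq P,\qquad \tau P\tau^{-1}=P,$$
and every element of $P$ is locally affine on a dense open set. The last condition is preserved by products, inverses and $\theta$. So $H$ is stable.

Let $P$ be stable. If the image of a chart $e$ lies in the interior of the image of a chart $e'$, then $e=e'fe_b$ for some $f\in F$, and so $\sigma_e(P)\leq\sigma_{e'}(P)$. Moreover, $z\sigma_e(g)z^{-1}=\sigma_{ze\tau^{-1}}(\tau g\tau^{-1})$.

Let $\bS$ be the circle $\R/\langle z\rangle$. An {\it arc} is a non-empty connected open subset of $\bS$ that is not dense. A chart $e$ is {\it into} the arc $U$ if its image lies in a lift of $U$. For such a chart, put
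$$\bsig_e(g)=\prod_{k\in\Z}z^k\sigma_e(g)z^{-k}\in\Homeo(\R).$$
Define
$$Y_U=\bigcup_e\bsig_e(P'),\qquad T_U=\bigcup_e\bsig_e(F')\leq Y_U,\qquad G(P)=\langle\, Y_U\mid U\text{ an arc}\,\rangle.$$
The unions are over the charts into $U$, and they are directed by the previous paragraph.

For $t\in T_U$, we have $t\bsig_e(g)t^{-1}=\bsig_{te}(g)$, and so $tY_Vt^{-1}=Y_{tV}$ for every arc $V$. The group $T_U$ is transitive on the charts into a given lift of $U$. Indeed, interpolation gives an element of $\bigcup_e\bsig_e(F)$ taking one chart to another. We may replace it by its commutator with an element that moves its support off the image of the first chart. In particular, $T_U$ moves any compact subset of $U$ into any subarc. Since any two arcs meet a common arc, it also follows that
\begin{equation}\label{conj}
\text{the groups $\bsig_e(P)$ are all conjugate under $\langle\, T_U\mid U\text{ an arc}\,\rangle$.}
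\end{equation}

A {\it ring} is a cover of $\bS$ by arcs $U_1,\dots,U_n$, where $n\geq4$, such that $U_i$ meets exactly $U_{i-1}$ and $U_{i+1}$ (indices mod $n$), and $U_i$ contains an arc that is disjoint from both.

\begin{lem}\label{arcs}
Let $P$ be stable.
\begin{enumerate}[(i)]
\item The groups $Y_U$ form a repeating class.
\item If $U$, $V$ and $U\cup V$ are arcs, then $Y_{U\cup V}=\langle Y_U,Y_V\rangle$.
\item $G(P)=\langle Y_{U_1},\dots,Y_{U_n}\rangle$ for every ring $U_1,\dots,U_n$.
\item $G(P)$ is torsion-free, infinite and simple.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $e$ be a chart into $U$. Choose $t,t'\in T_U$ such that $e$, $te$ and $t'e$ have disjoint images. For $g,h\in\bsig_e(P)$, we have $[g,h]=[[g,t],[h,t']]$, so $Y_U$ is perfect. Every finitely generated subgroup of $Y_U$ lies in some $\bsig_e(P')$, and then $t$ satisfies (D1).

For (D2), choose disjoint arcs $V_1,V_2,V_3\subset U$ such that $ee_a$, $ee_b$, $ee_c$ are charts into them. Put $K_i=Y_{V_i}$, and let $\alpha_1,\alpha_2,\alpha_3$ send $\bsig_e(g)$ to
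$$\bsig_{ee_a}(g),\qquad \bsig_{ee_b}(\theta^2g),\qquad \bsig_{ee_c}(\theta g),$$
respectively. By \eqref{rec}, their product sends $\bsig_e(g)$ to $\bsig_e(\theta g)$. The required conjugating elements exist by the transitivity of $T_U$.

(ii) We may assume that neither arc contains the other. Each element of $Y_{U\cup V}$ lies in $Y_W$ for an arc $W$ with closure in $U\cup V$. Some $t\in T_V$ moves $W$ into $U$, and then $Y_W\leq t^{-1}Y_Ut$.

(iii) By (ii), the right-hand side contains $Y_{W_j}$ for every $j$, where $W_j=\bigcup_{i\neq j}U_i$. Let $W$ be any arc. There is an arc $V$ that is disjoint from $W$ and contained in $W_j$, for $j=1$ or $j=2$. The compact set $\bS\smallsetminus W_n$ also lies in $W_j$, so some $t\in T_{W_j}$ moves it into $V$. Then $W\subseteq tW_n$, and $Y_W\leq tY_{W_n}t^{-1}$.

(iv) The group $G(P)$ is a non-trivial subgroup of $\Homeo(\R)$, so it is torsion-free and infinite. Its elements are locally affine on dense open sets. By Lemma \ref{twist}(iii), it contains no non-trivial power of $z$, so it acts faithfully on $\bS$. Simplicity now follows by Higman's argument \cite{Higman}. A non-trivial normal subgroup $N$ contains an element $x$ that moves some arc $V$ off itself. For $g,h\in Y_V$, we have $[g,h]=[[g,x],h]\in N$. Since $Y_V$ is perfect, $Y_V\leq N$. By \eqref{conj}, $N=G(P)$.
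\end{proof}

\begin{prop}\label{smith}
If $P$ is stable and $G=G(P)$ is finitely generated, then $G$ has the strong Smith property.
\end{prop}

\begin{proof}
Let $X$ be a $d$-dimensional $G$-CW-complex such that $G$ acts trivially on $H_*(X;R)$. Put $E=\mathrm{Hom}(R,\Q/\Z)$. Then $H^*(-;E)=\mathrm{Hom}(H_*(-;R),\Q/\Z)$. So $G$ acts trivially on $H^*(X;E)$, and it suffices to show that $H^*(X,X^G;E)=0$.

Choose a ring $U_1,\dots,U_n$ with $n\geq d+2$. For non-empty $I\subseteq\{1,\dots,n\}$, put $K_I=\langle Y_{U_i}\mid i\in I\rangle$. Suppose that $I$ is a proper subset. By Lemma \ref{arcs}(ii), $K_I$ is the direct product of the groups $Y_V$, where $V$ runs over the components of $\bigcup_{i\in I}U_i$. So $\cM^*_{K_I}$ is acyclic, by Lemma \ref{arcs}(i) and Corollary \ref{local}. For $I=\{1,\dots,n\}$, we have $K_I=G$ by Lemma \ref{arcs}(iii), and $\cM_G^*=C^*(X,X^G;E)$ since $G$ is finitely generated.

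Finitely generated subgroups $A_i\leq Y_{U_i}$ give subcomplexes $X_i=X^{A_i}$ and an exact Mayer--Vietoris sequence of cochain complexes with coefficients in $E$,
$$0\to C^*\big(X,\textstyle\bigcup_iX_i\big)\to\bigoplus_iC^*(X,X_i)\to\bigoplus_{i<j}C^*(X,X_i\cap X_j)\to\cdots\to C^*\big(X,\bigcap_iX_i\big)\to0.$$
Taking the directed union over all choices of the $A_i$, we obtain an exact sequence
$$0\to\mathcal N^*\to\bigoplus_{|I|=1}\cM^*_{K_I}\to\cdots\to\bigoplus_{|I|=n-1}\cM^*_{K_I}\to C^*(X,X^G;E)\to0,$$
where $\mathcal N^*$ vanishes in degrees above $d$. The $n-1$ middle complexes are acyclic. Hence $H^j(X,X^G;E)\cong H^{j+n-1}(\mathcal N^*)=0$ for all $j\geq0$.
\end{proof}

\subsection{Finite presentability}
We now take $P=H$. The use of Brown's criterion and ascending HNN extensions in this subsection follows \cite{HL23}. Let $\widetilde H$ be the directed union of the groups $\sigma_e(H)$ over all charts $e$. For a triadic interval $J$, let $H(J)$ be the subgroup of elements of $\widetilde H$ supported in $J$.

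\begin{lem}\label{cut}
Every $h\in\widetilde H$ agrees with an even triadic map near each triadic point. Suppose that $h$ preserves a triadic interval $J$, and let $h_J$ equal $h$ on $J$ and the identity elsewhere. Then $h_J\in\sigma_e(H)$ for every chart $e$ whose image contains $J$.
\end{lem}

\begin{proof}
Write $h=\sigma_{e'}(g)$, where the image of $e'$ contains $J$, and put $g$ in the form \eqref{nf}. Near the endpoints of the intervals of the partition, $g$ agrees with $f$. As the partition can be arbitrarily fine, this gives the first assertion.

Now choose the partition so fine that $e'^{-1}(J)$ is a union of its intervals. Then $h_J$ is the product of a triadic map supported in $J$ and of elements $\sigma_{e'e_u}(\theta g_u)$ with $e'(I_u)\subseteq J$. The first factor lies in $\sigma_e(F)$. The others lie in $\sigma_e(H)$, because $e^{-1}e'e_u$ agrees on $I_1$ with an element of $F$.
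\end{proof}

In particular, $H([x,y])\cong H$ if $x$ is even and $y$ is odd.

\begin{lem}\label{hnn}
Let $J=[x,y]$ be a triadic interval with $x$ even, and let $D$ be a finitely presented group. Let $\chi:H(J)\times D\to\Z^m$ be a homomorphism that is surjective on $H(J')$ for every triadic interval $J'\subseteq J$. Then $\ker\chi$ is finitely presented. In particular, $H(J)$ is finitely presented.
\end{lem}

\begin{proof}
Choose $t\in H(J)$ whose slope just to the left of $y$ is $3$. After multiplying $t$ by an element supported away from $y$, we may assume that $\chi(t)=0$. Choose an odd point $y_1\in(x,y)$ such that $t$ is affine on $[y_1,y]$, and put $y_2=t^{-1}(y_1)\in(y_1,y)$. Lifting a basis of $\Z^m$ to elements with disjoint supports, we get a homomorphism $s:\Z^m\to H([y_1,y_2])$ with $\chi s=\mathrm{id}$. Put
$$Q=\{\,q\,s(\chi(q))^{-1}\mid q\in H([x,y_1])\times D\,\}\leq\ker\chi.$$
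Then $Q\cong H\times D$ is finitely presented, by Proposition \ref{Hfp}.

The first components of the elements of $Q$ are supported in $[x,y_2]$, and $Q$ contains every element of $\ker\chi$ whose first component is supported in $[x,y_1]$. Hence $tQt^{-1}\leq Q$. Since $t^{-j}(y_1)\to y$, the union of the groups $t^{-j}Qt^j$ is the kernel of the homomorphism $\ker\chi\to3^\Z$ given by the slope at $y$. So $\ker\chi$ is an ascending HNN extension of $Q$, and is finitely presented. For the last assertion, take $m=0$ and $D=1$.
\end{proof}

\begin{prop}\label{Gfp}
The group $G=G(H)$ is finitely presented.
\end{prop}

\begin{proof}
Let $\Gamma$ be generated by the groups $\bsig_e(H)$, for all charts $e$ into arcs. Given $e$, choose a ring such that $e$ is into $U_1$ and its image in $\bS$ misses the other $U_i$. Then $\bsig_e(H)$ normalises $Y_{U_1}$ and centralises the other $Y_{U_i}$. By Lemma \ref{arcs}(iii), $G$ is normal in $\Gamma$. By \eqref{conj}, each $\bsig_e(H)$ surjects onto $\Gamma/G$, which is therefore finitely generated abelian. Let $\chi:\Gamma\to\Z^m$ be the map onto $\Gamma/G$ modulo its torsion subgroup. Since $G$ has finite index in $\ker\chi$, it suffices to show that $\ker\chi$ is finitely presented.

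Let $\Delta$ be the simplicial complex whose simplices are the sets of even points $x_0<\dots<x_r$ of $\R$ with $x_r<z(x_0)$. Any finite set of vertices lies in a finite set in which consecutive points are adjacent. The full subcomplex on such a set is collapsible, since the link of its least vertex is a non-empty simplex. So $\Delta$ is contractible.

On each compact interval, an element of $\Gamma$ agrees with an element of $\widetilde H$. So $\Gamma$ acts on $\Delta$, by Lemma \ref{cut}. We claim that the stabiliser of $x_0<\dots<x_r$ is
\begin{equation}\label{stab}
H([x_0,x_1])\times\cdots\times H([x_r,x_{r+1}]),\qquad x_{r+1}=z(x_0),
\end{equation}
where each factor is extended to commute with $z$.

The stabiliser fixes each $x_i$, so it is contained in \eqref{stab} by Lemma \ref{cut}. By the same lemma, $H(J)\leq\Gamma$ for every proper triadic subinterval $J$ of $[x_0,z(x_0)]$. It remains to treat $h\in H([x_0,z(x_0)])$. After multiplying $h$ by a triadic map supported in the interior, we may assume that it fixes an interior triadic point. By Lemma \ref{cut}, it is then a product of two elements supported in proper subintervals. This proves the claim.

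The groups $T_U$ together act transitively on the vertices. By \eqref{stab} and interpolation, the stabiliser of $x_0$ is transitive on the $r$-simplices with least vertex $x_0$. So $\Gamma$ is transitive on $r$-simplices. Every triadic interval contains the image of a chart, so $\chi$ is surjective on $H(J')$ for every triadic $J'\subseteq[x_0,z(x_0)]$. Hence $\ker\chi$ is transitive on $r$-simplices too. Its simplex stabilisers are the kernels of $\chi$ on the groups \eqref{stab}, and these are finitely presented by Lemma \ref{hnn}. Brown's criterion completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G=G(H)$. By Lemma \ref{arcs}(iv) and Propositions \ref{Gfp} and \ref{smith}, it is torsion-free, infinite, simple and finitely presented, and it has the strong Smith property.

Suppose that each $H_i(X;\Bbbk)$ is finite-dimensional. Finitely generated linear groups are residually finite \cite{Malcev}, so, as in \cite{Pet}, $G$ acts trivially on $H_*(X;\Bbbk)$. Hence $H_*(X^G;\Bbbk)\cong H_*(X;\Bbbk)$. In degree $0$, this shows that $X^G\neq\emptyset$.
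\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Every countable left-orderable group embeds in a finitely generated perfect left-orderable group $L$ \cite{DS}. The group $L$ acts faithfully on the lexicographically ordered set $L\times\Q$, which is order-isomorphic to the set of gaps. So we may regard $L$ as a subgroup of $\Homeo[0,1]$ that permutes the gaps affinely. Put $L_1=\sigma_b(L)$, and let $P$ be generated by $H$ and all $\theta^k(L_1)$ with $k\geq0$.

Since $L$ commutes with every $\rho(g)$, equation \eqref{tau} and Lemma \ref{twist}(ii) show that $\tau^kL_1\tau^{-k}=\sigma_b(\phi^kL\phi^{-k})$. This is an $F$-conjugate of $L_1$, so $\tau$ normalises $P$. Also $\sigma_b(P)\leq P$, because $L_1$ and $\theta(P)$ are supported in $I_1$. It follows that $P$ is stable.

By \eqref{rec}, $P=\langle H,L_1,\theta(L_1)\rangle$. Since $L$ is perfect, $P'$ is generated by $H'$ and the $H$-conjugates of $L_1$ and $\theta(L_1)$. Fix a chart $e$ into an arc $U$, and choose $t\in T_U$ that moves its image off itself. For $h\in H$, the element $[\bsig_e(h),t]\in G(H)$ acts on $\bsig_e(P)$ by conjugation as $\bsig_e(h)$ does. So, by \eqref{conj}, $G(P)$ is generated by $G(H)$, $\bsig_e(L_1)$ and $\bsig_e(\theta L_1)$. Thus $G(P)$ is finitely generated and contains a copy of $L$. Lemma \ref{arcs}(iv) and Proposition \ref{smith} give the remaining properties.

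Finally, there are $2^{\aleph_0}$ isomorphism types of finitely generated left-orderable groups \cite{HL19}, while a countable group has only countably many finitely generated subgroups.
\end{proof}

\begin{thebibliography}{BBBS26}

\bibitem[ABJ+09]{ABJ}
G.~Arzhantseva, M.~R. Bridson, T.~Januszkiewicz, I.~J. Leary, A.~Minasyan, and J.~\'Swi\k{a}tkowski.
\newblock Infinite groups with fixed point properties.
\newblock {\em Geom. Topol.}, 13(3):1229--1263, 2009.

\bibitem[BBBS26]{BBBS}
Saar Bader, Shaked Bader, U.~Bader, and R.~Sauer.
\newblock Fixed point properties and cohomology of Banach representations of arithmetic groups.
\newblock arXiv:2609.24951, 2026.

\bibitem[BDH80]{BDH}
G.~Baumslag, E.~Dyer, and A.~Heller.
\newblock The topology of discrete groups.
\newblock {\em J. Pure Appl. Algebra}, 16:1--47, 1980.

\bibitem[Ber89]{Berrick}
A.~J. Berrick.
\newblock Universal groups, binate groups and acyclicity.
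\newblock In {\em Group theory (Singapore, 1987)}, pages 253--266. de Gruyter, 1989.

\bibitem[BG98]{BG}
M.~G. Brin and F.~Guzm\'an.
\newblock Automorphisms of generalized Thompson groups.
\newblock {\em J. Algebra}, 203:285--348, 1998.

\bibitem[Bro82]{Brown}
K.~S. Brown.
\newblock {\em Cohomology of groups}, volume~87 of {\em Graduate Texts in Mathematics}.
\newblock Springer, 1982.

\bibitem[Bro84]{Brown84}
K.~S. Brown.
\newblock Presentations for groups acting on simply-connected complexes.
\newblock {\em J. Pure Appl. Algebra}, 32:1--10, 1984.

\bibitem[Bro87]{Brown87}
K.~S. Brown.
\newblock Finiteness properties of groups.
\newblock {\em J. Pure Appl. Algebra}, 44:45--75, 1987.

\bibitem[CK08]{CK}
I.~Chatterji and M.~Kassabov.
\newblock New examples of finitely presented groups with strong fixed point properties.
\newblock arXiv:0809.3719, 2008.

\bibitem[DS20]{DS}
A.~Darbinyan and M.~Steenbock.
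\newblock Embeddings into left-orderable simple groups.
\newblock arXiv:2005.06183, 2020.

\bibitem[Far09]{Farb}
B.~Farb.
\newblock Group actions and Helly's theorem.
\newblock {\em Adv. Math.}, 222(5):1574--1588, 2009.

\bibitem[FFS25]{FFS}
F.~Fournier-Facio and B.~Sun.
\newblock Dimensions of finitely generated simple groups and their subgroups.
\newblock arXiv:2503.01987, 2025.

\bibitem[Hig54]{Higman}
G.~Higman.
\newblock On infinite simple permutation groups.
\newblock {\em Publ. Math. Debrecen}, 3:221--226, 1954.

\bibitem[HL19]{HL19}
J.~Hyde and Y.~Lodha.
\newblock Finitely generated infinite simple groups of homeomorphisms of the real line.
\newblock {\em Invent. Math.}, 218:83--112, 2019.

\bibitem[HL23]{HL23}
J.~Hyde and Y.~Lodha.
\newblock Finitely presented simple left-orderable groups in the landscape of Richard Thompson's groups.
\newblock arXiv:2302.04805, 2023.

\bibitem[Mal40]{Malcev}
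A.~Malcev.
\newblock On isomorphic matrix representations of infinite groups.
\newblock {\em Rec. Math. [Mat. Sbornik] N.S.}, 8/50:405--422, 1940.

\bibitem[Mat71]{Mather}
J.~N. Mather.
\newblock The vanishing of the homology of certain groups of homeomorphisms.
\newblock {\em Topology}, 10:297--298, 1971.

\bibitem[Pet25]{Pet}
N.~Petrosyan.
\newblock Simple groups with strong fixed-point properties.
\newblock arXiv:2505.15761, 2025.

\bibitem[Smi41]{Smith}
P.~A. Smith.
\newblock Fixed-point theorems for periodic transformations.
\newblock {\em Amer. J. Math.}, 63:1--8, 1941.

\end{thebibliography}

\end{document}
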